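\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{The Korteweg--de Vries Equation on the Circle\\ with Point Dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Russell and Zhang introduced a feedback law which damps the periodic KdV equation at a single point, and showed that small solutions tend to their mean. We settle the problem for data of arbitrary size: every $L^2$ solution is global and converges either to its mean or to one of an explicit countable family of standing cnoidal waves. The main ingredient is a rigidity theorem for the undamped equation: a periodic solution with a critical point that moves at constant speed during some interval of time is a travelling wave. This is false for the linearised equation. The proof combines the simultaneous analysis of both equations of the Lax pair with the determinant method of Diophantine geometry and with Nevanlinna theory.
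\end{abstract}

\section{Introduction}

The Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
u_t+uu_x+u_{xxx}=0
\end{equation}
models long waves in a shallow channel. On the circle $\T=\R/\Z$ it conserves the volume $\int u\,dx$ and the energy $\int u^2dx$. Russell and Zhang \cite{RZ1,RZ2} proposed to remove energy at one point, without changing the volume, by posing \eqref{kdv} on $0<x<1$ with
\begin{equation}\label{bc}
u(1,t)=u(0,t),\quad u_x(1,t)=\alpha u_x(0,t),\quad u_{xx}(1,t)=u_{xx}(0,t),\qquad |\alpha|<1 .
\end{equation}
These conditions give
\begin{equation}\label{energy}
\frac{d}{dt}\int_0^1u^2dx=-(1-\alpha^2)\,u_x(0,t)^2 .
\end{equation}

Solutions of small amplitude decay exponentially to their mean. This was proved in \cite{RZ2} for $\alpha\ne-1/2$ and by Sun \cite{Sun} for $\alpha=-1/2$. For a damping distributed over an open set, the corresponding question for large amplitudes was answered by Laurent, Rosier and Zhang \cite{LRZ}, using unique continuation from that set. To our knowledge, the long-time behaviour of large solutions of \eqref{kdv}--\eqref{bc} has remained open. The obstacle is that \eqref{energy} controls only one of the three Cauchy data on the line $x=0$, so that the usual unique continuation theorems do not apply. The same obstacle occurs for the boundary conditions of Rosier \cite{Ros}. There, local results have been obtained by centre manifold methods \cite{CCS,TCSC}, standing cnoidal waves were found in \cite{DN}, and the Lax operator has been used to find obstructions to controllability \cite{ZL}.

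We prove that on the circle a single trace is enough.

\begin{theorem}\label{rigid}
Let $u\in C(\R;H^2(\T))$ be a real solution of \eqref{kdv}, and let $x_0,V\in\R$. If $u_x(x_0+Vt,t)=0$ for all $t$ in a non-empty open interval, then $u(x,t)=u(x-Vt,0)$ for all $x$ and $t$.
\end{theorem}

This may be compared with \cite{EHR}, where a solution is shown to be a travelling wave if its entire profile is symmetric at all times. Theorem \ref{rigid} depends on the nonlinearity. Indeed, let $0<j<l$ be integers and linearise \eqref{kdv} about the constant $4\pi^2(j^2+jl+l^2)$. The modes $j$ and $l$ then have the same frequency $\omega$, and $\mathrm{Re}\,[e^{i\omega t}(le^{2\pi ijx}-je^{2\pi ilx})]$ is a non-stationary solution with a critical point fixed at $x=0$.

Let $M\in\R$. For each integer $n\ge1$ with $4\pi^2n^2>M$, define $\varrho_n\in(0,1)$ and $\phi_n^\pm$ by
\begin{equation}\label{cnoidal}
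M=4\pi^2n^2\Big(1-24\sum_{j\ge1}\frac{j\varrho_n^{2j}}{1-\varrho_n^{2j}}\Big),\qquad
\phi_n^\pm(x)=M+96\pi^2n^2\sum_{j\ge1}\frac{j(\pm\varrho_n)^j}{1-\varrho_n^{2j}}\cos2\pi jnx .
\end{equation}

\begin{theorem}\label{main}
Let $|\alpha|<1$, and let $u_0\in L^2(0,1)$ be real with mean $M$. Then \eqref{kdv}--\eqref{bc} has a unique mild solution $u\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1(\T))$ with $u(0)=u_0$. As $t\to\infty$, $u(t)$ converges in $L^2$ either to $M$ or to one of the stationary solutions $\phi_n^\pm$. The limit is $M$ whenever
\[
\|u_0-M\|<\Delta(M):=\min_n\|\phi_n^+-M\| .
\]
The number $\Delta(M)$ is positive and cannot be replaced by a larger one.
\end{theorem}

Section \ref{sec2} treats the initial-boundary value problem, starting from a global relation in the sense of Fokas \cite{Fok}. Theorem \ref{rigid} is proved in section \ref{sec3}, in four stages.
\begin{enumerate}
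\item \textit{The invariant torus.} The solution lies on an analytic torus of finite dimension. The frequencies of the open spectral gaps, of which there may be infinitely many, therefore belong to a finitely generated group.
\item \textit{The frequencies.} If infinitely many gaps are open, the asymptotic series of their frequencies diverges. A counting argument then shows that the gaps longer than about $e^{-n^4}$ are very sparse.
\item \textit{The inverse problem.} Sparseness allows us to isolate the contribution of one such gap to $u_x(0,t)$. It follows that the $n$th gap is $O(\exp(-cn^{3+\delta}))$ for some $\delta>0$.
\item \textit{Complex time.} With this decay, the solutions of the $t$-part of the Lax pair are meromorphic of finite order. This forces the boundary values to be constant.
\end{enumerate}
Theorem \ref{main} is deduced in section \ref{sec4}.

\paragraph{Notations and Conventions}
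\begin{itemize}
\item Solutions of \eqref{kdv} are real, and $\|\cdot\|$ is the norm of $L^2=L^2(0,1)$.
\item We write $X_T=C([0,T];L^2)\cap L^2(0,T;H^1(\T))$, where $0<T\le1$.
\item The positive constants $c,C$ may change from line to line. In section \ref{sec3} they may depend on the solution, but not on gap indices or on sets of gaps.
\end{itemize}

\section{The initial-boundary value problem}\label{sec2}

\subsection{The linearised equation and the global relation}

Let $A=-\partial_x^3$, defined on the functions in $H^3(0,1)$ which satisfy \eqref{bc}. Its adjoint is $\partial_x^3$, with the middle condition replaced by $\chi'(0)=\alpha\chi'(1)$. Both operators are dissipative, so $A$ generates a contraction semigroup.

\begin{prop}\label{linear}
Let $v_0\in L^2$, $F\in L^1(0,T;L^2)$ and $v(t)=e^{tA}v_0+\int_0^te^{(t-s)A}F(s)\,ds$. Then, with the trace defined by density,
\begin{gather}
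\|v\|_{X_T}+\|v_x(0,\cdot)\|_{L^2(0,T)}\le C\big(\|v_0\|+\|F\|_{L^1L^2}\big),\label{kato}\\
\tfrac{d}{dt}\|v\|^2=-(1-\alpha^2)v_x(0,t)^2+2(F,v),\label{en}\\
\tfrac{d}{dt}(v,\chi)=(v,\chi''')+(\alpha-1)v_x(0,t)\chi'(0)+(F,\chi),\qquad\chi\in C^\infty(\T).\label{weak}
\end{gather}
If in addition $v_0=0$ and $F\in L^2(0,T;L^1)$, then $v_x(1,t)=\alpha v_x(0,t)$ for almost all $t$, and
\begin{equation}\label{gain}
\|v\|_{L^2(0,T;H^2(0,1))}\le C\|F\|_{L^2L^1}.
\end{equation}
\end{prop}

\begin{proof}
The identities follow by integration by parts for regular data. They extend by density once the estimates are known, and \eqref{en} gives the trace bound. It remains to estimate $v$ in $L^2H^1$ and $L^2H^2$.

Let $y=(1+ik^3-A)^{-1}f$ with $k$ real and $|k|$ large. Label the roots of $\kappa^3=-1-ik^3$ so that $\kappa_0=ik+O(k^{-2})$, $\mathrm{Re}\,\kappa_1\le-c|k|$ and $\mathrm{Re}\,\kappa_2\ge c|k|$. The functions $y_j=\frac13(\kappa_jy+y'+y''/\kappa_j)$ satisfy $y_j'=\kappa_jy_j+f/(3\kappa_j)$, and $y^{(l)}=\sum_j\kappa_j^{l-1}y_j$ for $l=0,1,2$. Hence
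\[
y_j(x)=e^{\kappa_j(x-x_j)}y_j(x_j)+I_j(x),\qquad I_j(x)=\frac1{3\kappa_j}\int_{x_j}^xe^{\kappa_j(x-\xi)}f(\xi)\,d\xi ,
\]
where we choose $x_0=x_1=0$ and $x_2=1$ to keep the exponentials bounded.

Put $p=y'(0)$ and $\beta=(1-\alpha)/3\in(0,2/3)$. The boundary conditions read $y_j(1)-y_j(0)=-\beta p$; together with the last display, they give the global relation. Let $E=|I_0(1)|+|I_1(1)|+|I_2(0)|$. Up to errors $O(E)+o(|p|)$, the cases $j=1,2$ yield $y_1(0)=\beta p$ and $y_2(0)=0$. Consequently $y_0(0)=(1-\beta)p$ and $y_0(1)=(1-2\beta)p$, up to the same errors. Since $|e^{\kappa_0}|\to1$ and $|1-2\beta|<1-\beta$, the case $j=0$ gives $|p|\le CE$. Thus $|y_j(x)|\le CE+|I_j(x)|$.

It follows that $\|y\|_{W^{2,\infty}}\le C\|f\|_{L^1}$. This also holds for bounded $k$, since the Green's function and its first two $x$-derivatives are then bounded. Plancherel's theorem in $t$ gives \eqref{gain}. Moreover, $\int|I_j(x)|^2k^2dk\le C\|f\|^2$ uniformly in $x$, the integral being over large $|k|$. For $j=0$ this is Plancherel's theorem, and for $j=1,2$ it is the $L^2$ boundedness of the Laplace transform. Hence $\int_0^\infty e^{-2t}\|e^{tA}f\|_{H^1}^2dt\le C\|f\|^2$, and Minkowski's inequality gives \eqref{kato}.
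\end{proof}

\subsection{The nonlinear equation}

A mild solution of \eqref{kdv}--\eqref{bc} is a function $u\in X_T$ given by the formula of proposition \ref{linear} with $F=-uu_x$.

\begin{prop}\label{nonlinear}
For every $u_0\in L^2$ there is a unique global mild solution. It conserves the mean, satisfies \eqref{energy}, and has the following properties.
\begin{enumerate}
\item[(a)] The maps $u_0\mapsto u\in X_T$ and $\cO_T:u_0\mapsto u_x(0,\cdot)\in L^2(0,T)$ are real analytic.
\item[(b)] The norm of $tu$ in $L^2(0,1;H^2(0,1))$ is bounded in terms of $\|u_0\|$.
\item[(c)] If $f_i\rightharpoonup0$ in $L^2$ and $D\cO_T(u_0)f_i\to0$, then $\|f_i\|\to0$.
\item[(d)] A solution of \eqref{kdv} in $C([0,T];H^2(\T))$ with $u_x(0,t)\equiv0$ is a mild solution.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\|(uv)_x\|_{L^1L^2}\le CT^{1/4}\|u\|_{X_T}\|v\|_{X_T}$. As in \cite{Ros}, the contraction principle gives a unique local solution, which depends analytically on $u_0$ and exists for a time determined by $\|u_0\|$. Equations \eqref{en} and \eqref{weak} give \eqref{energy} and the conservation of the mean. Hence the solution is global and (a) holds. Part (b) is \eqref{gain} applied to $tu$, with $F=u-tuu_x$.

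For (c), let $v_i$ solve $v_t=Av-(uv)_x$ with $v_i(0)=f_i$. Then $v_i$ is bounded in $X_T$, $\partial_tv_i$ is bounded in $L^1H^{-2}$, and $v_i\rightharpoonup0$ in $L^2H^1$. By the Aubin--Lions--Simon lemma, $v_i\to0$ in $L^2L^\infty$. Equation \eqref{en} gives
\[
\|f_i\|^2=\|v_i(t)\|^2+(1-\alpha^2)\int_0^t\partial_xv_i(0,s)^2ds+\int_0^t\!\!\int_0^1u_xv_i^2\,dx\,ds ,
\]
and the average of the right-hand side over $0<t<T$ tends to zero.

For (d), integration by parts gives $\frac d{dt}(u,\chi)=(u,A^*\chi)-(uu_x,\chi)$ for all $\chi\in D(A^*)$. This identity characterises mild solutions.
\end{proof}

\section{The periodic equation with a fixed critical point}\label{sec3}

We now prove theorem \ref{rigid}. Replacing $u$ by $u(x+x_0+Vt,t)-V$ and translating time, we may assume that $u_x(0,t)=0$ for $|t|\le2T$. We must show that $u$ is independent of $t$.

\subsection{The invariant torus}

We use the Birkhoff coordinates of Kappeler and P\"oschel \cite{KP}. These form a real analytic diffeomorphism $u\mapsto(z_n)_{n\ge1}$ from the real $L^2$ functions with a given mean onto the complex sequences with $\sum n|z_n|^2<\infty$. Along a solution, $z_n(t)=e^{i\varpi_nt}z_n(0)$ with real constants $\varpi_n$. The idea of obtaining analyticity in time from finitely many determining modes is familiar in dissipative dynamics, see \cite{HR}.

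\begin{prop}\label{torus}
The solution $u$ is smooth, and $u_x(0,t)=0$ for all $t\in\R$. There exist an integer $r\ge0$, a vector $\nu\in\R^r$ and a real analytic map $\theta\mapsto u_\theta$ from $(\R/2\pi\Z)^r$ to $L^2$, whose image is the closure of the orbit, such that $u(t)=u_{\nu t}$.
\end{prop}

\begin{proof}
For some $N$, the derivative at $u(0)$ of the map $(\cO_T,z_1,\dots,z_N)$ is bounded below on functions of mean zero. Otherwise there would be unit vectors $f_N\rightharpoonup0$ with $D\cO_Tf_N\to0$, contrary to proposition \ref{nonlinear}(c). Composing this map with a left inverse of its derivative and applying the inverse function theorem, we obtain a real analytic map $\Gamma$ such that
\begin{equation}\label{graph}
v=\Gamma\big(z_1(v),\dots,z_N(v)\big)
\end{equation}
for all $v$ near $u(0)$ which have the same mean and satisfy $\cO_T(v)=0$.

By proposition \ref{nonlinear}(d), this applies to $v=u(t)$ for small $|t|$. Hence $t\mapsto u(t)\in L^2$ is analytic near $0$. It is analytic on $\R$, because time translation along the orbit is a linear isometry in the coordinates $z$. By repeated use of $u_{xxx}=-u_t-(u^2)_x/2$, it is analytic with values in every $H^m(\T)$. In particular $u_x(0,t)\equiv0$.

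Let $\mathcal G$ be the closure of the set of sequences $(e^{i\varpi_nt})_n$, $t\in\R$, in the product of the circles indexed by the $n$ with $z_n(0)\ne0$. This compact connected group acts freely on the closure of the orbit, where $\cO_T=0$. By \eqref{graph}, the projection of $\mathcal G$ to the components $n\le N$ has a discrete, hence finite, kernel. For larger $N$ it is therefore injective. Thus $\mathcal G$ is a torus of finite dimension $r$, and its action has the form $z_n(u_\theta)=e^{il_n\cdot\theta}z_n(0)$ with $l_n\in\Z^r$. By \eqref{graph}, $u_\theta$ is analytic near $\theta=0$, and it is analytic everywhere by the same isometry argument.
\end{proof}

\subsection{The direct problem}

The function $q=-u/6$ solves $q_t=6qq_x-q_{xxx}$, which has the Lax pair
\begin{equation}\label{lax}
\psi_{xx}=(q-\lambda)\psi,\qquad\psi_t=(2q+4\lambda)\psi_x-q_x\psi .
\end{equation}
We recall its classical spectral theory, for which we refer to \cite{MT,KP}, and to \cite{BDGL} for the angular variables used here.

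The spectrum of $-\partial_x^2+q$ on $\R$ does not depend on $t$. It is $[\lambda_0,\infty)$ with a sequence of gaps removed. The $n$th gap has midpoint $E_n=\pi^2n^2+O(1)$ and length $\gamma_n$, which decays faster than any power of $n$. Let $S=\{n:\gamma_n>0\}$. The open gaps and the point $\lambda_0$ are at mutual distances at least $4d_0>0$. For $n\in S$, the $n$th Dirichlet eigenvalue on $[x,x+1]$ is
\[
\mu_n=E_n+\tfrac12\gamma_n\cos\varphi_n(x,t).
\]
The angles $\varphi_n$ at $x=0$ are continuous functions on the isospectral set, and they determine the potential. Every real potential has a complex neighbourhood in $L^2$ on which the functions $\mu_n-\pi^2n^2$ are holomorphic and uniformly bounded.

Write $\lambda=\lambda_0+k^2$ and $R_j=(\lambda-E_j)^2-\gamma_j^2/4$. Taking $\sqrt{R_j}\sim\lambda$ at infinity, define
\[
\Pi_j=\frac{\sqrt{R_j}}{\lambda-\mu_j},\qquad Y=k\prod_{j\in S}\Pi_j,\qquad Y_n=k\prod_{j\in S\setminus\{n\}}\Pi_j .
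\]
Near a gap we take $\mathrm{Re}\,k>0$ and regard $Y_n$ as a function of $\lambda$. The Dubrovin equations and the trace formula are
\begin{gather}
\partial_x\varphi_n=2Y_n(\mu_n),\qquad\partial_t\varphi_n=2(2q+4\mu_n)Y_n(\mu_n),\label{dub}\\
q=\lambda_0-\sum_{n\in S}\gamma_n\cos\varphi_n,\qquad q_x=2\sum_{n\in S}\gamma_nY_n(\mu_n)\sin\varphi_n .\label{trace}
\end{gather}
For $\lambda<\lambda_0$, the two Floquet solutions of \eqref{lax} take on the line $x=0$ the positive values
\begin{equation}\label{floquet}
\psi_\pm(t)=\Big(\frac{Y(0,0)}{Y(0,t)}\Big)^{1/2}\exp\Big(\pm i\int_0^t\big(2q(0,s)+4\lambda\big)Y(0,s)\,ds\Big).
\end{equation}

We have $\log\Pi_j=\int\xi(s)(\lambda-s)^{-1}ds$, where the integral is over the $j$th gap and $\xi=\pm\frac12$. Expanding $(\lambda-s)^{-1}$ with a remainder gives, at distance at least $d_0$ from the gaps,
\begin{equation}\label{Yexp}
Y=\sqrt\lambda\,\Big(1-\frac q{2\lambda}+O(\lambda^{-2})\Big),\qquad(2q+4\lambda)Y=4\lambda^{3/2}+O(\lambda^{-1/2}).
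\end{equation}
The same formulae hold for $Y_n$ at $\lambda=\mu_n$. On the torus of proposition \ref{torus}, the angle $\varphi_n$ at $x=0$ equals $m_n\cdot\theta$ plus a periodic function, for some $m_n\in\Z^r$. Its mean frequency is therefore $\omega_n:=m_n\cdot\nu$. Equations \eqref{dub} and \eqref{Yexp} give, uniformly in $x$ and $t$,
\begin{equation}\label{speeds}
\partial_x\varphi_n=2\pi n+O(1/n),\qquad\partial_t\varphi_n=\omega_n+O(1/n),\qquad\omega_n=(2\pi n)^3+O(n).
\end{equation}
We measure the gaps by
\[
w_n=\log(2+1/\gamma_n),\qquad n\in S .
\]

\begin{prop}\label{height}
For $n\in S$ we have $|m_n|\le Cw_n$ and $w_n\ge cn^3$.
\end{prop}

\begin{proof}
By proposition \ref{torus} and compactness, the functions $\theta\mapsto\mu_n-E_n$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of the torus. Suppose that the $l$th component $m_{n,l}$ of $m_n$ is not zero. On the $l$th coordinate circle, $\mu_n-E_n$ has at least $2|m_{n,l}|$ zeros and attains the value $\gamma_n/2$. Jensen's inequality in a strip gives $|m_{n,l}|\le Cw_n$. The second assertion follows from $|\omega_n|\le C|m_n|$ and \eqref{speeds}.
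\end{proof}

\subsection{The frequencies}

\begin{prop}\label{diverge}
Suppose that $S$ is infinite. There is a formal series $f=4X^3+\dots\in\R((1/X))$ such that $\omega_n$ has the complete asymptotic expansion $2f(\pi n)$ as $n\to\infty$ in $S$. This series diverges, and hence is transcendental over $\R(X)$.
\end{prop}

\begin{proof}
Let $\cD$ be the set of $k$ with $|k|\ge k_0$ and $|\lambda-E_j|\ge e^{-j^2}$ for all $j\in S$. Here $k_0$ is large, and the circle $|k|=k_0$ avoids the excluded sets. Since $\gamma_j\le Ce^{-cj^3}$, the expansion \eqref{Yexp} holds to all orders, uniformly in $\cD$ and in $(x,t)$. Let $\langle\cdot\rangle$ denote the time average at $x=0$, which exists by proposition \ref{torus}. The holomorphic functions
\[
P(k)=\int_0^1Y(x,0)\,dx,\qquad\Omega(k)=\langle(2q+4\lambda)Y\rangle
\]
have complete expansions in $\cD$ with real coefficients, beginning with $k$ and $4k^3$. Formal inversion of the first expansion gives a series $f$ such that $\Omega\sim f(P)$ to all orders in $\cD$.

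Let $n\in S$ be large and put $B(\lambda)=(2q+4\lambda)Y_n(\lambda)$. By \eqref{dub},
\[
\Omega=\sqrt{R_n}\,\Big\langle\frac{B(\lambda)-B(\mu_n)}{\lambda-\mu_n}\Big\rangle
+\frac{\sqrt{R_n}}2\Big\langle\frac{\partial_t\varphi_n}{\lambda-E_n-\frac12\gamma_n\cos\varphi_n}\Big\rangle .
\]
The last average is $\omega_n/\sqrt{R_n}$. The same calculation applies to $P$, because by \eqref{speeds} the angle $\varphi_n$ winds $n$ times over a period in $x$. Thus
\begin{equation}\label{local}
P=\pi n+a_n(\lambda)\sqrt{R_n},\qquad\Omega=\tfrac12\omega_n+b_n(\lambda)\sqrt{R_n},
\end{equation}
where $a_n,b_n$ are holomorphic and $O(n^3)$ in $|\lambda-E_n|<d_0$. Evaluation at $\lambda=E_n+e^{-n^2}$ gives $\omega_n\sim2f(\pi n)$.

Suppose that $f$ converges near infinity. After increasing $k_0$, the function $F=\Omega-f(P)$ is holomorphic in $\cD$ and decays faster than any power of $k$. By Cauchy's theorem, all moments $\int_{\partial\cD}\zeta^jF(\zeta)\,d\zeta$ vanish. The small components of $\partial\cD$ have length $O(e^{-j^2})$, so $\int_{\partial\cD}e^{-is\zeta}F(\zeta)\,d\zeta$ is an entire function of $s$, and it is identically zero. Multiply it by $e^{isk}$, with $\mathrm{Im}\,k>k_0$, and integrate over $s>0$. This gives $\int_{\partial\cD}F(\zeta)(\zeta-k)^{-1}d\zeta=0$, that is, $F(k)=0$. Hence $\Omega=f(P)$ in $\cD$.

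Write $f(\pi n+y)=f_0(y^2)+yf_1(y^2)$. In the annulus $e^{-n^2}<|\lambda-E_n|<2e^{-n^2}$, equation \eqref{local} now gives
\[
f_0(a_n^2R_n)-\tfrac12\omega_n=\sqrt{R_n}\,\big(b_n-a_nf_1(a_n^2R_n)\big).
\]
The square of this identity extends to the full disc. Since $R_n$ has simple zeros, both sides vanish identically. The function $P$ is not constant, so neither is $a_n^2R_n$. Hence $f_0$ is constant and $f''(\pi n)=0$. This is impossible for large $n$, because $f''(X)\sim24X$.

Thus $f$ diverges. Algebraic Laurent series converge, so $f$ is transcendental.
\end{proof}

The next result is proved by a version of the determinant method of Bombieri and Pila \cite{BP}. Related finiteness theorems over non-archimedean fields appear in \cite{BCN}. We need a statement which allows a divergent series and makes no Diophantine assumption on $\nu$.

\begin{prop}\label{sparse}
Let $\cN=\{n\in S:w_n\le n^4\}$. The number of elements of $\cN\cap[N,N^2]$ is bounded independently of $N$.
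\end{prop}

\begin{proof}
Suppose that $[N_i,N_i^2]$ contains at least $i$ elements of $\cN$, where $N_i\to\infty$. For $n\in\cN$ we know that $|m_n|\le Cn^4$, and that $m_n\cdot\nu$ has the transcendental asymptotic series $\tilde f(n):=2f(\pi n)$.

\emph{A valued field.} Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. For a real sequence $x=(x_i)$ bounded by a power of $N_i$, put $v(x)=-\lim_{\mathcal U}\log|x_i|/\log N_i$. The quotient of the ring of these sequences by the ideal $\{v=\infty\}$ is a field $\K$, known as Robinson's field. The function $v$ is a non-archimedean valuation on $\K$ which is trivial on $\R$. We call the classes of integer sequences \emph{integers}. A non-zero integer has $v\le0$.

Choosing for each $i\ge a$ the $a$th element of $\cN\cap[N_i,N_i^2]$, we obtain integer points $\mathbf x_a=(\mathbf n_a,\mathbf m_a)\in\K^{1+r}$, $a\in\mathbb N$. The $\mathbf n_a$ are distinct, $v(\mathbf n_a)\le-1$, and all coordinates have $v\ge-8$. Moreover $\mathbf m_a\cdot\nu=\tilde f(\mathbf n_a)$, the series being convergent with respect to $v$.

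The polynomials which vanish at $\mathbf x_a$ for $\mathcal U$-almost all $a$ form a prime ideal $\mathcal I\subset\K[n,m]$, which is finitely generated. We keep only the infinitely many $\mathbf x_a$ at which all its generators vanish. Then $\mathcal A=\K[n,m]/\mathcal I$ is an integral domain of functions on these points.

\emph{Algebraic independence.} The elements $n$ and $m\cdot\nu$ of $\mathcal A$ are algebraically independent over $\K$. Indeed, let $Q\ne0$ be a polynomial in two variables over $\K$. Expanding its coefficients in a basis of their real span shows that $Q(X,\tilde f(X))$ is a non-zero Laurent series, and that the valuations of its coefficients are bounded below. By Strassmann's theorem, applied in the completion of $\K$, it has only finitely many zeros with $v(X)\le-1$.

Complete $t_1=n$, $t_2=m\cdot\nu$ by coordinates of $m$ to a transcendence basis $t_1,\dots,t_d$. On $\K[t_1,\dots,t_d]$, let $\tilde v$ be the least valuation of a coefficient. Extend $\tilde v$ to a real valuation of the fraction field of $\mathcal A$, which is a finite extension of $\K(t_1,\dots,t_d)$.

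\emph{The determinant.} Let $D$ be large. Among the monomials in $(n,m)$ of degree at most $2D$, choose a basis $e_1,\dots,e_h$ of their span in $\mathcal A$. Then $h\le CD^d$, $\tilde v(e_l)\ge-CD$ and $v(e_l(\mathbf x_a))\ge-16D$. Choose $h$ points for which $\det(e_l(\mathbf x_a))\ne0$. This determinant is an integer, so its valuation is at most $0$.

Counting coefficients gives a real polynomial $Q\ne0$ of degree at most $D$ with $Q(X,\tilde f(X))=O(X^{-D^2/4})$. Let $\Phi_1,\dots,\Phi_s$ be the products of $Q(t_1,t_2)$ with the monomials in $t_1,\dots,t_d$ of degree at most $D$. Then
\[
s\ge cD^d,\qquad v(\Phi_j(\mathbf x_a))\ge D^2/4-8D .
\]
The $\Phi_j$ are linearly independent real polynomials in $t_1,\dots,t_d$. Hence $\tilde v(\sum\xi_j\Phi_j)=\min_jv(\xi_j)$ for all $\xi\in\K^s$. Writing $\Phi_j=\sum_lg_{jl}e_l$, we deduce that
\[
\min_lv\Big(\sum_j\xi_jg_{jl}\Big)\le\min_jv(\xi_j)+CD .
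\]
So every diagonal entry of the Smith normal form of $(g_{jl})$ over the valuation ring has $v\le CD$. Therefore some $s\times s$ minor has $v\le CDs$.

Replace the corresponding $s$ basis elements by the $\Phi_j$. The determinant of values is multiplied, up to sign, by this minor, so its valuation is now at most $CDs$. Estimating it entry by entry, we find
\[
s(D^2/4-8D)-16Dh\le CDs .
\]
Since $h\le Cs$, this fails for large $D$.
\end{proof}

\subsection{The inverse problem}

Let $J\subset S$ be finite. Replace $S$ by $J$ in the definitions of $Y,Y_n$ and in \eqref{dub}--\eqref{floquet}, keeping $\lambda_0$, the gaps with index in $J$, and their angles at $(0,0)$. This defines a finite-gap solution $q^J$, not necessarily periodic in $x$, together with $\varphi_j^J$ and $\psi_\pm^J$.

We use the Its--Matveev formulae \cite{IM}, see also \cite[Ch.~3]{BBEIM} and \cite[Ch.~1]{GH}. On the curve $y^2=(\lambda-\lambda_0)\prod_{j\in J}R_j$, take the cycles lying over the gaps as $a$-cycles. The period matrix is $i\mathsf B$, with $\mathsf B$ real and positive definite. Put
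\[
\Theta(z)=\sum_{l\in\Z^J}\exp(-\pi\,l\cdot\mathsf Bl+il\cdot z).
\]
There are real vectors $\zeta,U,W$ and, for each $\lambda<\lambda_0$, real vectors $\zeta_\pm$ and real numbers $C_\pm,\beta_\pm$, such that
\begin{equation}\label{im}
q^J=\mathrm{const}-2\partial_x^2\log\Theta(\zeta+Ux+Wt),\qquad
\psi^J_\pm(t)=C_\pm e^{\beta_\pm t}\,\frac{\Theta(\zeta_\pm+Wt)}{\Theta(\zeta+Wt)} .
\end{equation}
Up to sign and a constant, $Ux+Wt$ is the Abel image of the Dirichlet divisor. Its $j$th component therefore differs from $\pm\varphi_j^J$ by a bounded function.

\begin{prop}\label{theta}
Let $\eta_J=\sum_{j\in S\setminus J}\gamma_j$. The following estimates hold uniformly in $J$.
\begin{enumerate}
\item[(a)] At $x=0$ we have $|\varphi_j-\varphi_j^J|\le Cj^3\eta_Je^{C|t|}$ for $j\in J$, and
\begin{equation}\label{defect}
q^J_x(0,t)=-2\pi\sum_{j\in S\setminus J}j\gamma_j\sin\big(\omega_jt+\varphi_j(0,0)\big)+O\big(\eta_Je^{C|t|}\big).
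\end{equation}
\item[(b)] For real $z$ we have $c\le\Theta(z)\le C$ and $|W\cdot\nabla\Theta(z)|\le C$.
\item[(c)] For real $z$, $\sigma\ge1$, $|\mathrm{Im}\,x|\le1$ and $|\mathrm{Im}\,t|\le\sigma$,
\[
\log|\Theta(z+Ux+Wt)|\le C+C\sigma^2\sum_{j\in J,\ w_j\le C\sigma j^3}j^3 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) The gaps are uniformly separated. Hence $Y_j(\mu_j)=O(j)$, its derivative with respect to $\varphi_l$ is $O(j\gamma_l)$, and deleting the gaps outside $J$ changes it by $O(j\eta_J)$. The right-hand side of the time equation in \eqref{dub} obeys the same bounds with $j^3$ in place of $j$. Let $d(t)=\sum_{j\in J}\gamma_j|\varphi_j-\varphi_j^J|$. Then
\[
|\partial_t(\varphi_j-\varphi_j^J)|\le Cj^3\big(d(t)+\eta_J\big),
\]
and Gronwall's inequality gives the first estimate. Now subtract the trace formulae for $q_x$ and $q_x^J$. Using \eqref{speeds} and the hypothesis $q_x(0,t)=0$, we obtain \eqref{defect}.

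(b) The vectors $U,W$ consist of mean frequencies of the angles, so \eqref{dub} gives $|U_j|\le Cj$ and $|W_j|\le Cj^3$. Let $l\in\R^J$, and let $\eta$ be the holomorphic differential with $a$-periods $l$. Riemann's bilinear relation gives $l\cdot\mathsf Bl=\frac i2\int\eta\wedge\bar\eta$. On one sheet, surround each gap by a confocal ellipse with minor semi-axis $d_0$. The annuli between the gaps and the ellipses are disjoint, and the $j$th has modulus at least $cw_j$. By the Cauchy--Schwarz inequality, it contributes at least $cw_jl_j^2$ to the integral. Thus
\begin{equation}\label{period}
\pi\,l\cdot\mathsf Bl\ge c_1\sum_{j\in J}w_jl_j^2,\qquad c_1>0 .
\end{equation}
Together with $w_j\ge cj^3$, this proves the upper bounds. It also shows that $\Theta$ is the convolution of $\prod_j\vartheta_j(z_j)$ with a Gaussian probability measure, where $\vartheta_j(z)=\sum_{l\in\Z}e^{-c_1w_jl^2+ilz}$. On the real line, $\vartheta_j>0$ by Poisson summation, and $\vartheta_j\ge1-Ce^{-c_1w_j}$. This proves the lower bound.

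(c) By \eqref{period}, $|\Theta|\le\prod_j\sum_{l\in\Z}\exp(-c_1w_jl^2+C_1\sigma j^3|l|)$. If $c_1w_j\ge2C_1\sigma j^3$, the $j$th factor is at most $1+Ce^{-cj^3}$. In any case it is at most $\exp(C\sigma^2j^3)$, as one sees by completing the square and using $w_j\ge cj^3$.
\end{proof}

We can now improve the exponent in proposition \ref{height}.

\begin{prop}\label{better}
There is $\delta>0$ such that $w_n\ge cn^{3+\delta}$ for all $n\in S$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of indices $N\to\infty$ in $S$ with $w_N=N^{3+o(1)}$. By proposition \ref{sparse}, the sets $\cN\cap[N^{9/10},N^{11/10}]$ have bounded cardinality. Pass to a subsequence along which this cardinality is constant and the exponents $\log j/\log N$ of the elements converge. We can then fix $\delta\in(0,1/10)$ such that every element of
\[
G=\cN\cap[N^{1-\delta},N^{1+\delta}]
\]
is $N^{1+o(1)}$. Note that $N\in G$. Let $n\in G$ maximise $j\gamma_j$ over $G$, and put
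\[
\varepsilon=n\gamma_n\ge\exp(-N^{3+o(1)}),\qquad J=S\cap[1,N^{1-\delta}),\qquad\tau=\Theta(\zeta+Ux+Wt).
\]
We estimate in two ways the integral
\[
I=\int_{\R}\tau(0,t)^3\,q_x^J(0,t)\,e^{-t^2-i\omega_nt}\,dt .
\]

An index $j\in S\setminus(J\cup G)$ either exceeds $N^{1+\delta}$ or satisfies $w_j>j^4\ge N^{18/5}$. The sum of $j\gamma_j$ over these indices is therefore $o(\varepsilon)$. Also $\eta_J=o(\varepsilon)$, since $G$ has bounded cardinality. Thus \eqref{defect} becomes
\[
q_x^J(0,t)=-2\pi\sum_{j\in G}j\gamma_j\sin\big(\omega_jt+\varphi_j(0,0)\big)+o(\varepsilon)e^{C|t|}.
\]
By proposition \ref{theta}(b), the function $\tau(0,t)^3e^{-t^2}$ has integral at least $c$, and its derivative is bounded in $L^1$. Write the sines as exponentials. The term of frequency $\omega_n$ contributes at least $c\varepsilon$ in modulus. By \eqref{speeds}, the distances of all the other frequencies from $\omega_n$ tend to infinity, so their contribution is $o(\varepsilon)$ after an integration by parts. Hence $|I|\ge c\varepsilon$.

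On the other hand, $\tau^3q_x^J=-2(\tau^2\tau_{xxx}-3\tau\tau_x\tau_{xx}+2\tau_x^3)$ is entire. Apply proposition \ref{theta}(c) with $\sigma=N^\delta$. The indices in the sum which lie outside $\cN$ satisfy $j\le C\sigma$. For the others, proposition \ref{sparse} gives $\sum_{j\in\cN\cap J}j^3\le CN^{3-3\delta}$. Therefore
\[
\log|\tau|\le C\sigma^6+C\sigma^2N^{3-3\delta}\le CN^{3-\delta},\qquad|x|\le1,\quad|\mathrm{Im}\,t|\le\sigma .
\]
Using Cauchy's estimates in $x$ and moving the contour to $\mathrm{Im}\,t=-\sigma$, we obtain
\[
|I|\le\exp\big(CN^{3-\delta}-\sigma\omega_n\big)=\exp\big(-N^{3+\delta+o(1)}\big).
\]
This contradicts $|I|\ge c\varepsilon$.
\end{proof}

\subsection{The $t$-part of the Lax pair in complex time}

\begin{prop}\label{mero}
For every $\lambda<\lambda_0$, the functions $\psi_\pm(t)$ extend to meromorphic functions of finite order on $\mathbb C$.
\end{prop}

\begin{proof}
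Take $J=S\cap[1,N]$ and let $N\to\infty$. By proposition \ref{theta}(a) and equation \eqref{floquet}, $\psi_\pm^J(t)\to\psi_\pm(t)$ for real $t$. By proposition \ref{better}, the sum in proposition \ref{theta}(c) involves only $j\le C\sigma^{1/\delta}$. Hence the theta functions in the second formula of \eqref{im} are bounded by $\exp(C(1+|t|)^C)$ on $\mathbb C$, and they lie between $c$ and $C$ on $\R$. Evaluation at $t=0$ and $t=1$ shows that $C_\pm$ and $\beta_\pm$ are bounded. By Montel's theorem, $\psi_\pm$ is a quotient of entire functions of finite order.
\end{proof}

\begin{proof}[Proof of theorem \ref{rigid}]
Put $g(t)=q(0,t)$, $Z(t)=3g^2-q_{xx}(0,t)$ and $b=2g+4\lambda$. The functions $g$ and $Z$ are bounded on $\R$. Let $\lambda$ range over a half-line $(-\infty,\lambda_1)$, with $\lambda_1<\lambda_0$, on which $b<0$ for real $t$. Since $q_x(0,t)=0$, the Lax pair gives at $x=0$
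\[
\psi_t=b\psi_x,\qquad\psi_{xt}=\big(b(g-\lambda)-q_{xx}\big)\psi .
\]
Hence every non-zero linear combination $\psi$ of $\psi_\pm$ satisfies
\begin{equation}\label{ode}
\frac{\psi''}{\psi}-\frac{b'}{b}\,\frac{\psi'}{\psi}=K_\lambda:=-16\lambda^3+4\lambda Z+2g(Z-g^2),
\end{equation}
where primes denote $t$-derivatives. By \eqref{floquet}, $\psi_+'\psi_--\psi_+\psi_-'=2iY(0,0)\,b$. Thus $g$ is meromorphic of finite order. By \eqref{ode}, $K_\lambda$ and $Z$ are meromorphic.

\emph{There are no poles.} Fix $t_0\in\mathbb C$, and let $l$ and $l'$ be the orders of $\psi$ and $b$ at $t_0$. By \eqref{ode}, $K_\lambda$ has at most a double pole there, with the integer coefficient $l(l-1)-ll'$. This coefficient is an affine function of $\lambda$, so it is constant. Therefore $Z$ has at most a simple pole, and $g(Z-g^2)$ has at most a double pole. A pole of $g$ would give $g(Z-g^2)$ a pole of order at least three. So $g$ is holomorphic at $t_0$, and $K_\lambda$ has at most a simple pole.

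For all but at most one $\lambda$ we have $l'=0$. Then $l(l-1)=0$ for every $\psi$. A two-dimensional space of meromorphic functions contains elements of different orders, so some $\psi$ has $l=0$. By \eqref{ode}, $K_\lambda$ is holomorphic at $t_0$. This holds for all but at most one $\lambda$, and hence for all $\lambda$.

\emph{The boundary values are constant.} Nevanlinna's lemma on the logarithmic derivative \cite{Lai} states that $m(\rho,F^{(j)}/F)=O(\log\rho)$ for a non-zero meromorphic function $F$ of finite order, where $m$ is the proximity function. By \eqref{ode}, the entire function $K_\lambda$ has characteristic $O(\log\rho)$, so it is a polynomial. It is bounded on $\R$, so it is constant. Hence $Z$ and $g(Z-g^2)$ are constant, and so is $g$.

Equation \eqref{ode} now reads $\psi''=K_\lambda\psi$, with $K_\lambda>0$ for large negative $\lambda$. The bounded function $\psi_+\psi_-=Y(0,0)/Y(0,t)$ is a linear combination of $1$ and $\exp(\pm2\sqrt{K_\lambda}\,t)$, so it is constant. By analytic continuation in $\lambda$, all the $\mu_n(0,t)$ are constant, and by continuity so are the angles $\varphi_n(0,t)$. These angles determine the potential. Therefore $u$ is independent of $t$.
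\end{proof}

\noindent\textbf{Remark 3.1} The last argument requires finite order, which the bound $w_n\ge cn^3$ does not provide: under that bound the theta series need only converge in a strip of the $t$-plane. Propositions \ref{diverge}, \ref{sparse} and \ref{better} serve to pass this borderline. They are not needed for finite-gap solutions.

\section{The long-time limit}\label{sec4}

\begin{proof}[Proof of theorem \ref{main}]
Existence and uniqueness were proved in proposition \ref{nonlinear}. We first list the periodic stationary solutions $\phi$ with mean $M$ and $\phi'(0)=0$. They satisfy $\phi''+\phi^2/2=\mathrm{const}$. The non-constant real periodic solutions of this equation are the translates of $-12\wp(x+\omega')$, where the Weierstrass function $\wp$ has a rectangular lattice with imaginary half-period $\omega'$. The real period must be $1/n$ for an integer $n\ge1$, and the origin must be a crest or a trough. The classical Fourier series of $\wp$, with nome $\varrho_n$, gives \eqref{cnoidal}. The bracket in \eqref{cnoidal} decreases strictly from $1$ to $-\infty$ as $\varrho_n$ runs over $(0,1)$. So the stationary solutions in question form the countable set $\mathcal E_M=\{M\}\cup\{\phi_n^\pm\}$.

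By \eqref{energy} and proposition \ref{nonlinear}(b), every interval $[j,j+1]$ contains a time at which $u$ is bounded in $H^2(0,1)$, uniformly in $j$. By the continuity of the semiflow, the orbit is precompact in $L^2$. Its $\omega$-limit set is thus non-empty, connected and invariant, and by \eqref{energy} the norm is constant on it.

Let $v$ be a solution starting in this set. Then $v_x(0,t)=0$ by \eqref{energy}. By propositions \ref{linear} and \ref{nonlinear}(b), $v$ belongs to $L^2_{\rm loc}((0,\infty);H^2(\T))$ and solves \eqref{kdv} on the circle. Solutions in this class are unique, by the $L^2$ estimate for their difference. Hence, for almost every $t_0>0$, $v$ coincides for $t\ge t_0$ with the global periodic $H^2$ solution through $v(t_0)$. By theorem \ref{rigid}, it is stationary. Letting $t_0\to0$, we find $v(0)\in\mathcal E_M$. A connected countable metric space is a single point, so $u(t)$ converges.

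Finally, $\varrho_n$ has a limit in $(0,1)$ as $n\to\infty$, so $\|\phi_n^\pm-M\|\to\infty$. The minimum $\Delta(M)$ is therefore attained and positive. Since $\|u(t)-M\|$ does not increase, the limit is $M$ whenever $\|u_0-M\|<\Delta(M)$. A wave attaining the minimum shows that this bound is sharp.
\end{proof}

\noindent\textbf{Remark 4.1} Every constant is thus asymptotically stable among states of the same mean. This includes the constants $4\pi^2(j^2+jl+l^2)$, at which the linearised problem has undamped oscillations.

\section{Conclusion}

The Russell--Zhang feedback drives every solution of finite energy to a stationary state. The only obstructions to convergence to the mean are the cnoidal waves \eqref{cnoidal}, which stand with a crest or a trough at the damping point. Our results leave the following questions unanswered.
\begin{enumerate}
\item The proof gives no rate of convergence. Above the threshold $\Delta(M)$, it does not say which stationary state is selected.
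\item For Rosier's boundary conditions \cite{Ros}, an undamped solution satisfies $u=u_x=0$ at both ends, but $u_{xx}$ need not take equal values there. Theorem \ref{rigid} applies only when it does.
\item We have used integrability throughout section \ref{sec3}. We do not know whether theorem \ref{rigid} holds for other nonlinearities.
\end{enumerate}

\end{document}
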